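# The index of a conformal subnet: finite depth, discreteness, and the values up to 10

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an inclusion of local Möbius covariant nets on $S^1$ with finite index $d>1$ has depth at most $2\lfloor d\rfloor-2$. No rationality is assumed, and the bound is sharp. It follows that only finitely many index values occur in any bounded interval. We then show that every index $d\le 10$ belongs to an explicit list of 21 numbers. All 21 are attained by commutative Q-systems, and at least 18 by conformal nets. In particular, the index values of conformal subnets are determined exactly below $(9+3\sqrt5)/2\approx7.854$.

## 1. Introduction

Let $\mathcal J$ be the set of finite values of the Jones index $[\mathcal B(I):\mathcal A(I)]$, for inclusions $\mathcal A\subset\mathcal B$ of local Möbius covariant nets on $S^1$. Let $\mathcal Q$ be the set of dimensions of connected commutative Q-systems in unitary braided tensor categories, which may have infinitely many simple objects. Then $\mathcal J\subset\mathcal Q$; see §2.

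### Previous results

Carpi, Kawahigashi and Longo [CKL] proved that
$$\mathcal J\cap[1,3+\sqrt3]=\Big\{1,\ 2,\ 3,\ \tfrac{5+\sqrt5}2,\ 4,\ 3+\sqrt3\Big\}.$$
They test the possible principal graphs against an obstruction coming from locality. The classification of subfactors has since reached index $5\frac14$ [JMS, AMP], so their method now leaves finitely many candidates up to $5\frac14$.

Bischoff [B2] showed that the index is the weight of a finite hypergroup. For completely rational nets he identified it with the quotient of the global dimensions of a fusion category and a fusion subcategory. This structure theory is developed further in [DNRX, GR].

To our knowledge, it was not known whether finite index implies finite depth for general nets. Nor was it known whether the index values can accumulate, even for completely rational nets.

### New results

**Theorem A.** *A connected commutative Q-system of dimension $d>1$ in a unitary braided tensor category has a principal graph of depth at most $2\lfloor d\rfloor-2$. In particular, this holds for every conformal subnet of finite index $d>1$. For each integer $d\ge2$, the bound is attained by a conformal subnet.*

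**Corollary B.** *For every real $x$, the sets $\mathcal Q\cap[1,x]$ and $\mathcal J\cap[1,x]$ are finite. Only finitely many principal graphs occur for conformal subnets of index at most $x$.*

Put
$$\delta_n=\frac{n+4+\sqrt{n^2+4n}}2,\qquad \beta=\frac{7}{4\sin^2(\pi/7)},\qquad \gamma=1+\Big(1+2\cos\frac{\pi}{15}\Big)^2,$$
and
$$L=\{1,2,\dots,10\}\cup\{\delta_1,\dots,\delta_7\}\cup\{2\delta_1,\ 2\delta_2,\ \beta,\ \gamma\}.$$
The irrational elements of $L$ are listed below.

| value | approximately | realized by a net in §6 |
|---|---|---|
| $\delta_1=(5+\sqrt5)/2$ | 3.618 | yes |
| $\delta_2=3+\sqrt3$ | 4.732 | yes |
| $\delta_3=(7+\sqrt{21})/2$ | 5.791 | yes |
| $\delta_4=4+2\sqrt2$ | 6.828 | yes |
| $2\delta_1=5+\sqrt5$ | 7.236 | yes |
| $\delta_5=(9+3\sqrt5)/2$ | 7.854 | not decided |
| $\delta_6=5+\sqrt{15}$ | 8.873 | not decided |
| $\beta$ | 9.296 | yes |
| $2\delta_2=6+2\sqrt3$ | 9.464 | yes |
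| $\gamma$ | 9.740 | yes |
| $\delta_7=(11+\sqrt{77})/2$ | 9.887 | not decided |

**Theorem C.** *We have $\mathcal Q\cap[1,10]=L$ and*
$$L\setminus\{\delta_5,\delta_6,\delta_7\}\ \subset\ \mathcal J\cap[1,10]\ \subset\ L.$$
*In particular, the index values of conformal subnets below $(9+3\sqrt5)/2$ are exactly*
$$1,\ 2,\ 3,\ \tfrac{5+\sqrt5}2,\ 4,\ 3+\sqrt3,\ 5,\ \tfrac{7+\sqrt{21}}2,\ 6,\ 4+2\sqrt2,\ 7,\ 5+\sqrt5 .$$

The new content of Theorem C is that no other values occur; the examples come from known constructions. The proof uses the classification of subfactors only up to index $9/2$.

We do not decide whether $\delta_5,\delta_6,\delta_7$ lie in $\mathcal J$. They do if the Drinfeld centers of three known near-group categories are representation categories of conformal nets, as the reconstruction conjecture stated in [B1] predicts.

## 2. The depth bound

A unitary tensor category is a rigid C\*-tensor category with simple unit, closed under direct sums and subobjects. We take it to be strict. Braidings are unitary. We write $d(X)$ for the dimension of $X$, and $\langle X\rangle$ for the full tensor subcategory that $X$ generates.

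A Q-system is an associative unital algebra $(A,m,\eta)$ such that, with $\Delta=m^*$ and $\varepsilon=\eta^*$,
$$m\Delta=1,\qquad (m\otimes1)(1\otimes\Delta)=\Delta m=(1\otimes m)(\Delta\otimes1).$$
It is *connected* if $\operatorname{Hom}(\mathbf 1,A)=\mathbb C\eta$. In that case $\varepsilon\eta=d(A)$, which is the index of the associated irreducible subfactor. It is *commutative* if $mc_{A,A}=m$.

The even vertices of the principal graph at distance at most $2n$ from the root are the simple subobjects of $A^n=A^{\otimes n}$. The odd vertices at distance at most $2n-1$ are the simple submodules of the free left $A$-module $A\otimes A^{n-1}$. The *depth* is the supremum of the distances from the root.

A finite index inclusion of local nets $\mathcal A\subset\mathcal B$ is irreducible [DLR, Cor. 2.7]. Its dual canonical endomorphism is therefore a connected commutative Q-system in the category of covariant finite index DHR sectors of $\mathcal A$ [LR]. Local and global intertwiners between such sectors coincide [GL]. So this Q-system has the same principal graph as $\mathcal A(I)\subset\mathcal B(I)$, and $\mathcal J\subset\mathcal Q$.

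The model for our argument is the fact that a set with $d$ elements has no injective $n$-tuples for $n>d$. In symmetric categories this idea underlies Balmer's degree of a separable commutative algebra [Ba]. In a braided category, the projections expressing "$x_i=x_j$" need not commute. We use a norm computation that does not require them to commute.

Fix a connected commutative Q-system $A$ of dimension $d$. Write $1_k$ for the identity of $A^k$, and put
$$c^+_{X,Y}=c_{X,Y},\qquad c^-_{X,Y}=c_{Y,X}^*,\qquad c^\pm=c^\pm_{A,A},\qquad c=c^+.$$
Both signs give unitary braidings, and $mc^\pm=m$ and $c^\pm\Delta=\Delta$. For $1\le i\le k$, define morphisms $A^{k+1}\to A^k$ by
$$\mu^\pm_{k,i}=(1_{i-1}\otimes m\otimes1_{k-i})(1_i\otimes c^\pm_{A^{k-i},A}),\qquad
T_k^\pm=1_k\otimes\varepsilon-\sum_{i=1}^k\mu^\pm_{k,i}.$$
Thus $\mu^\pm_{k,i}$ carries the last strand over or under the intervening strands and multiplies it into strand $i$. All these morphisms are left $A$-module maps, with $A$ acting on the first factor.

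**Lemma 1.** *The following identities hold. In (a)–(c), one sign is used throughout.*

(a) $\mu_{k,i}(1_k\otimes\eta)=1_k=\mu_{k,i}\mu_{k,i}^*$.

(b) *For $i<j\le k$, we have $\mu_{k,i}\mu_{k,j}^*=\kappa^*\kappa$, where $\kappa=\mu_{j-1,i}\otimes1_{k-j}:A^k\to A^{k-1}$.*

(c) *For $k\ge2$, we have $T^\pm_k=(T^\pm_{k-1}\otimes1-1_{k-1}\otimes m)(1_{k-1}\otimes c^\pm)$.*

(d) $(T_k^+\otimes1)(1_k\otimes c)\big((T_k^-)^*\otimes1\big)=(T_k^-)^*\,T_k^+$.

*Proof.* (a) This follows from the unit law and $m\Delta=1$.

(b) We treat the sign $+$; the other sign is identical. Put $U=A^{j-i-1}$. The crossings with the last $k-j$ strands cancel, and one more crossing is absorbed by $c\Delta=\Delta$. What remains acts on the strands $i,\dots,j$, that is, on $A\otimes U\otimes A$, as
$$(m\otimes1_U\otimes1)(1\otimes c_{U,A}\otimes1)(1\otimes1_U\otimes\Delta).$$
By naturality,
$$(c_{U,A}\otimes1)(1_U\otimes\Delta)=(1\otimes c_{U,A}^*)(\Delta\otimes1_U)\,c_{U,A}.$$
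Substituting this and using the Frobenius relation gives $(1\otimes c_{U,A}^*)(\Delta m\otimes1_U)(1\otimes c_{U,A})$, as claimed.

(c) For $i<k$, the hexagon identity gives $\mu^\pm_{k,i}=(\mu^\pm_{k-1,i}\otimes1)(1_{k-1}\otimes c^\pm)$. For the remaining two terms, use $mc^\pm=m$ and $(\varepsilon\otimes1)c^\pm=1\otimes\varepsilon$.

(d) It suffices to prove
$$(f\otimes1)(1_k\otimes c)(g\otimes1)=gf\tag{1}$$
when $f$ is $1_k\otimes\varepsilon$ or $\mu^+_{k,i}$, and $g$ is $1_k\otimes\eta$ or
$$(\mu^-_{k,j})^*=(1_j\otimes c_{A,A^{k-j}})(1_{j-1}\otimes\Delta\otimes1_{k-j}).$$
If $f=1_k\otimes\varepsilon$ or $g=1_k\otimes\eta$, then (1) is naturality of $c$. Three cases remain.

*Case $i<j$.* Put $U=A^{k-i}$ and write $g=1_i\otimes g'$ with $g':U\to U\otimes A$. Then
$$(c_{U,A}\otimes1)(1_U\otimes c)(g'\otimes1)=c_{U\otimes A,A}(g'\otimes1)=(1\otimes g')\,c_{U,A}.$$
Tensoring on the left with $1_i$ and then multiplying strands $i$ and $i+1$ gives (1).

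*Case $i>j$.* Put $U=A^{k-j}$ and write $f=1_j\otimes f'$ with $f':U\otimes A\to U$. Then
$$(f'\otimes1)(1_U\otimes c)(c_{A,U}\otimes1)=(f'\otimes1)\,c_{A,U\otimes A}=c_{A,U}(1\otimes f').$$
Tensoring on the left with $1_j$ and precomposing with $\Delta$ on strand $j$ gives (1).

*Case $i=j$.* Put $U=A^{k-i}$ and omit the first $i-1$ strands. The Yang–Baxter equation on $A\otimes U\otimes A$ reads
$$(c_{U,A}\otimes1)(1_U\otimes c)(c_{A,U}\otimes1)=(1\otimes c_{A,U})(c\otimes1_U)(1\otimes c_{U,A}).$$
Hence the left side of (1) is $(1\otimes c_{A,U})(Z\otimes1_U)(1\otimes c_{U,A})$, where $Z=(m\otimes1)(1\otimes c)(\Delta\otimes1)$. Using $m=mc$ twice, we get
$$Z=(m\otimes1)\,c_{A\otimes A,A}\,(\Delta\otimes1)=(m\otimes1)(1\otimes\Delta)\,c=\Delta mc=\Delta m.$$
This gives (1). ∎

**Proposition 2.** *Let $n\ge2$, and let $v:Y\to A^n$ be an isometry with $Y\neq0$. Suppose that $fv=0$ for every left $A$-module map $f:A^n\to A^{n-1}$. Then $d\ge n+1$.*

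*Proof.* By Lemma 1(b) and its adjoint, $v^*\mu^\pm_{n,i}(\mu^\pm_{n,j})^*v=0$ for $i\ne j$. Together with Lemma 1(a) and $\varepsilon\eta=d$, this gives
$$v^*T_n^\pm(T_n^\pm)^*v=(d-2n+n)1_Y=(d-n)1_Y.\tag{2}$$
Put $p=1_{n-1}\otimes m=\mu^\pm_{n,n}$. The same identities give
$$v^*T_n^\pm p^*v=1_Y-1_Y=0.\tag{3}$$

Now put
$$S_\pm=T^\pm_{n-1}\otimes1,\qquad a_\pm=(S_\pm-p)^*v,\qquad \sigma=1_{n-1}\otimes c.$$
By Lemma 1(c) and (2), we have $a_\pm^*a_\pm=(d-n)1_Y$. By Lemma 1(c) and $c^\pm\Delta=\Delta$, we have $T_n^\pm p^*=(S_\pm-p)p^*$. So (3) gives $v^*S_\pm p^*v=1_Y$. By Lemma 1(d),
$$S_+\sigma S_-^*v=(T^-_{n-1})^*T^+_{n-1}v=0,$$
because $T^+_{n-1}:A^n\to A^{n-1}$ is a module map.

Since $p\sigma=p$ and $\sigma p^*=p^*$, we obtain
$$a_+^*\sigma a_-=v^*\big(S_+\sigma S_-^*-S_+p^*-pS_-^*+pp^*\big)v=(0-1-1+1)1_Y=-1_Y.$$
As $\sigma$ is unitary, $1\le\|a_+\|\,\|a_-\|=d-n$. ∎

**Proof of Theorem A.** Since $A\neq\mathbf 1$, we have $d\ge2$. A vertex at distance exactly $2n-1$, with $n\ge2$, is a simple submodule $Y$ of $A^n$ that does not occur in $A^{n-1}$. Its inclusion satisfies the hypothesis of Proposition 2, so $n\le\lfloor d\rfloor-1$. Hence every odd vertex has distance at most $2\lfloor d\rfloor-3$, and the depth is at most $2\lfloor d\rfloor-2$.

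For sharpness, let $d\ge2$ be an integer and let $\mathcal M$ be the $d$-th tensor power of a nontrivial net. The Q-system of $\mathcal M^{S_d}\subset\mathcal M^{S_{d-1}}$ is the permutation representation $A=\mathbb C^d$ in $\operatorname{Rep}(S_d)$. For $n<d-1$, every $n$-tuple in $\{1,\dots,d\}$ is fixed by a transposition, so $A^n$ does not contain the sign representation. But $A^{d-1}$ contains the regular representation. Thus the sign representation is at distance $2d-2$. ∎

**Proof of Corollary B.** A principal graph of index at most $x$ has norm at most $\sqrt x$. So each vertex has valence at most $x$, counted with multiplicity. By Theorem A the depth is at most $2x$. There are finitely many such rooted graphs, and in finite depth the index is the square of the graph norm. ∎

## 3. Tools for the classification

Write $\varphi=(1+\sqrt5)/2$. For a fusion subcategory $\mathcal E\subset\mathcal F$, write $[\mathcal F:\mathcal E]=\dim\mathcal F/\dim\mathcal E$.

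Call an algebraic integer $x$ *dominant* if all its Galois conjugates lie in $(0,x]$. By Kronecker's theorem, the dominant numbers below $4$ are the numbers $4\cos^2(\pi/h)$ with $h\ge3$. The first four are $1,2,\varphi^2,3$. Following Ostrik [O2], a nonzero algebraic integer is a *d-number* if its quotient by each of its conjugates is a unit.

We use the following known results.

**(F1)** A connected separable algebra $R$ in a unitary fusion category is isomorphic to a Q-system [CGGH]. So $d(R)$ is the index of an irreducible finite depth subfactor with even part $\langle R\rangle$. It is dominant, being the largest eigenvalue of a nonzero positive semidefinite integer matrix. If $B\subset R$ is a separable subalgebra, then $d(R)/d(B)$ is also dominant: regard $R$ as an algebra in the category of $B$-bimodules.

**(F2)** If $\mathcal F$ is a unitary fusion category, its Drinfeld center $Z(\mathcal F)$ is unitary modular [M]. For every fusion subcategory $\mathcal E\subset\mathcal F$, the center contains a connected commutative separable algebra of dimension $[\mathcal F:\mathcal E]$ [DMNO, Thm. 4.10]. Hence $[\mathcal F:\mathcal E]\in\mathcal Q$.

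**(F3)** Let $A$ be a connected commutative Q-system of dimension $d$ in a unitary modular category $\mathcal C$. Let $\mathcal F=\mathcal C_A$ be the unitary fusion category of $A$-modules, and $\mathcal D\subset\mathcal F$ the braided subcategory of local modules. Let $\alpha:\mathcal C\to\mathcal F$ be the free module functor. Then
$$\dim\mathcal C/\dim\mathcal F=[\mathcal F:\mathcal D]=d.$$
There is a braided equivalence $\mathcal C\boxtimes\mathcal D^{\rm rev}\simeq Z(\mathcal F)$, under which the forgetful functor is $X\boxtimes V\mapsto\alpha(X)\otimes V$ [DMNO, Lemma 3.11, Cors. 3.30 and 3.32].

**(F4)** In the setting of (F3), let $V^0$ denote the largest subobject of $V\in\mathcal F$ that lies in $\mathcal D$. Then for $X\in\mathcal C$,
$$\operatorname{Tr}(c_{A,X}c_{X,A})=d\cdot d_{\mathcal F}\big(\alpha(X)^0\big).$$
This is the vacuum column of the identity saying that the branching matrix intertwines the $S$-matrices of $\mathcal C$ and $\mathcal D$ [KO, §4].

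**(F5)** The global dimension of a fusion category is a d-number [O2].

**(F6)** Consider an irreducible finite depth subfactor of irrational index at most $9/2$. Its principal graph is one of the following, rooted at the end of a longest arm [JMS]:

- $A_{h-1}$ with $h=5$ or $h\ge7$;
- $D_{2n}$ with $n\ge3$;
- $E_6$ or $E_8$;
- one of the two Haagerup graphs or the two extended Haagerup graphs.

Let $d\in\mathcal Q$, realized by a Q-system $A$. By Theorem A, $\langle A\rangle$ is a braided fusion category, and it embeds in its Drinfeld center. So we may always assume the setting of (F3). It follows that **every element of $\mathcal Q$ is a dominant d-number**.

It also follows from (F2) and (F3) that $\mathcal Q$ is exactly the set of indices $[\mathcal F:\mathcal E]$ of inclusions of unitary fusion categories. Corollary B and Theorem C therefore apply to these indices too.

**Lemma 3.** *Let $x$ be an irrational dominant d-number, let $x'$ be its smallest conjugate, and put*
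$$y=\frac{(x-x')^2}{xx'}.$$

(a) *The number $y$ is dominant.*

(b) *If $y=n\in\mathbb Z$, then $x$ is a rational multiple of $\delta_n$.*

(c) *If $x/x'\le4.3$, then $y\in\{1,2\}$ and $x$ is an integer multiple of $\delta_y$.*

*Proof.* Put $q=x/x'>1$. It is a unit, so $y=q+q^{-1}-2$ is an algebraic integer. Every conjugate of $q$ is a quotient of two distinct conjugates of $x$, and so lies in $[q^{-1},q]\setminus\{1\}$. This proves (a).

Suppose $y=n$. Then $q=\delta_n-1$. Every Galois automorphism $\tau$ satisfies $\tau(x)/\tau(x')=q^{\pm1}$. Since $x$ and $x'$ are the extreme conjugates, $\tau$ either fixes both or exchanges them. Hence $x/\delta_n=xx'/(x+x')$ is rational. This proves (b).

If $q\le4.3$, then $y<2.54<\varphi^2$, so $y\in\{1,2\}$. The norms of $\delta_1$ and $\delta_2$ are the squarefree integers $5$ and $6$. So a rational multiple of either is an algebraic integer only if it is an integer multiple. This proves (c). ∎

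The next lemma collects structure that is essentially known. The numbers $w_k$ are the weights of Bischoff's hypergroup [B2], and part (b) is a form of local induction [FFRS]. We include a proof.

**Lemma 4.** *In the setting of (F3), put $r=\dim\operatorname{End}_{\mathcal C}(A)$.*

(a) *The algebra $\alpha(A)$ is a product of $r$ connected separable algebras $A_0=\mathbf 1,A_1,\dots,A_{r-1}$ in $\mathcal F$. Thus*
$$d=1+w_1+\dots+w_{r-1},\qquad w_k=d_{\mathcal F}(A_k),$$
*and each $w_k$ is dominant.*

(b) *Each $A_k^0$ is a connected commutative separable algebra in $\mathcal D$. In particular $d_{\mathcal F}(A_k^0)\in\mathcal Q$.*

(c) *If $w_k=1$ for some $k\geq1$, then $d/N\in\mathcal Q$ for some integer $N\ge2$.*

*Proof.* (a) The algebra $R=\alpha(A)$ is separable in $\mathcal F$ and commutative in $Z(\mathcal F)$. Write $e$ for half-braidings. For $a\in\operatorname{Hom}_{\mathcal F}(\mathbf 1,R)$, naturality gives $e_{R,R}(1\otimes a)=a\otimes1$. So $a$ is central in $R$.

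The algebra $\operatorname{Hom}_{\mathcal F}(\mathbf 1,R)=\operatorname{End}_R(R)$ is therefore commutative and semisimple. Its dimension is $\dim\operatorname{Hom}_{\mathcal C}(\mathbf 1,A\otimes A)=r$. Its minimal idempotents give the decomposition, and (F1) gives dominance.

Factors of dimension $1$ correspond to algebra maps $R\to\mathbf 1$. By adjunction these correspond to algebra endomorphisms of $A$. Such endomorphisms are automorphisms, because $A$ is simple as a module over itself. The identity gives $A_0$.

(b) Regard the semisimple category $\mathcal F_{A_k}$ as a module category over $\mathcal D$. The subalgebra $B=A_k^0$ is the internal endomorphism algebra of its simple object $A_k$. Hence $B$ is connected and separable [O1].

Let $\iota:B\to R$ be the inclusion. By (F3), $R$ and $B$ centralize each other in $Z(\mathcal F)$, so $e_{R,B}=e_{B,R}^{-1}$. Naturality of half-braidings in the second argument gives
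$$e_{R,R}(\iota\otimes\iota)=(\iota\otimes1)\,e_{R,B}\,(\iota\otimes1)=(\iota\otimes\iota)\,e_{B,B}^{-1}.$$
Since $R$ is commutative, so is $B$.

(c) By the proof of (a), the group $G=\operatorname{Aut}(A)$ is finite and nontrivial. For $g\in G$, put $f=m(g\otimes1)\Delta$. The Frobenius relations give
$$fm=m(f\otimes1)=m(g\otimes f).$$
The first equality makes $f$ a scalar $\lambda$, and the second then gives $\lambda g=\lambda1_A$. So for $g\neq1$ we have $\operatorname{Tr}(g)=\varepsilon f\eta=0$.

The fixed subalgebra $A^G$ therefore has dimension $d/|G|$. It is connected and commutative, and has trivial twist, as $A$ does. The $G$-invariant pairing $\varepsilon m$ restricts nondegenerately to it. Hence it is separable [KO, Thm. 3.3], and $d/|G|\in\mathcal Q$. ∎

**Lemma 5.** *In the setting of (F3), suppose that a fusion subcategory $\mathcal E\subset\mathcal F$ generates $\mathcal F$ together with $\mathcal D$. Then $d=[\mathcal E:\mathcal E\cap\mathcal D]$.*

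*Proof.* This is the standard argument with regular elements. Put $R_{\mathcal E}=\sum_{X\in\operatorname{Irr}\mathcal E}d(X)[X]$, and define $R_{\mathcal D}$ and $R_{\mathcal F}$ likewise. By (F3), the classes of objects of $\mathcal D$ are central in the fusion ring of $\mathcal F$. Hence
$$[X]R_{\mathcal E}R_{\mathcal D}=d(X)R_{\mathcal E}R_{\mathcal D}$$
for all $X$ in $\mathcal E$ or in $\mathcal D$. These objects generate $\mathcal F$, so by the Perron–Frobenius theorem $R_{\mathcal E}R_{\mathcal D}$ is a multiple of $R_{\mathcal F}$. The coefficient of $[\mathbf 1]$ shows that the multiple is $\dim(\mathcal E\cap\mathcal D)$. Taking dimensions gives
$$\dim\mathcal E\,\dim\mathcal D=\dim(\mathcal E\cap\mathcal D)\dim\mathcal F.\qquad∎$$

## 4. Subcategories of the even parts of small subfactors

**Lemma 6.** *Let $\mathcal E$ be the even part of an irreducible finite depth subfactor of irrational index $w\le9/2$. Let $\mathcal E_0\subsetneq\mathcal E$ be a fusion subcategory with $[\mathcal E:\mathcal E_0]\le10$. Then*
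$$[\mathcal E:\mathcal E_0]\in\{\delta_1,\ \delta_2,\ \delta_4,\ 2\delta_2,\ \beta,\ \gamma\}.$$
*Each of these six values occurs with $w<4$.*

*Proof.* Write $\langle X,Y\rangle=\dim\operatorname{Hom}(X,Y)$. For every graph in (F6), the Q-system is $\mathbf 1\oplus\rho$ with $\rho$ simple and self-dual, of dimension $t=w-1$. Since $\rho$ generates $\mathcal E$, it does not lie in $\mathcal E_0$. Thus for simple $\xi,\xi'\in\mathcal E_0$ we have $\langle\xi\rho,\xi'\rangle=0$, and
$$\langle\xi(\mathbf 1\oplus\rho),\xi'\rangle=\langle\xi,\xi'\rangle.$$
The left side counts paths of length two from $\xi$ to $\xi'$. So *the simple objects of $\mathcal E_0$ are leaves of the principal graph, and no two have a common neighbour.* We now go through the graphs.

**$A_{h-1}$.** Here
$$\dim\mathcal E=\frac{h}{4\sin^2(\pi/h)}>\frac{h^3}{4\pi^2}.$$
The far leaf has dimension $1$, and it is an even vertex exactly when $h$ is even. So $\dim\mathcal E_0=1$ for odd $h$, and $\dim\mathcal E_0\in\{1,2\}$ for even $h$. For $h\ge9$ the index exceeds $10$. The cases $h=5$ and $h=7$ give $\delta_1$ and $\beta$. For $h=8$ we have $\dim\mathcal E=8+4\sqrt2>10$, and the subcategory of invertible objects gives $\delta_4$.

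**$D_6$.** The even vertices have dimensions $1,\varphi^2,\varphi,\varphi$, so $\dim\mathcal E=\delta_1^2>10$. At most one fork leaf lies in $\mathcal E_0$. The only possible value is $\delta_1$.

**$D_{2n}$, $n\ge4$.** Here $\rho^2=\mathbf 1\oplus\rho\oplus\rho'$, where $\rho'$ is the vertex at distance $4$, which is not a leaf. For a fork leaf $\xi$, the object $\xi\rho$ is a sum of two distinct simple objects, both different from $\xi$. Hence
$$2=\langle\xi\rho,\xi\rho\rangle=\langle\bar\xi\xi,\rho^2\rangle=1+\langle\bar\xi\xi,\rho'\rangle.$$
So $\bar\xi\xi$ contains $\rho'$, and $\xi\notin\mathcal E_0$. Thus $\mathcal E_0$ is trivial. Since $t>2.8$, the index is at least $1+t^2+(t^2-t-1)^2>10$.

**$E_6$.** The even dimensions are $1,\ 1+\sqrt3,\ 1$. The proper subcategories have dimensions $1$ and $2$, and give $2\delta_2$ and $\delta_2$.

**$E_8$.** Here $t=1+2\cos(\pi/15)$. The even vertices have dimensions
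$$1,\qquad t,\qquad t^2-t-1=\varphi t,\qquad \varphi,$$
and the first and last are the even leaves. Thus $\dim\mathcal E=(1+\varphi^2)(1+t^2)>10$. By dimension, the last vertex $\xi$ satisfies $\xi^2=\mathbf 1\oplus\xi$. It generates a subcategory of index $1+t^2=\gamma$. For later use, note that $t-t^{-1}=\varphi^2$, so
$$(\gamma-1)+(\gamma-1)^{-1}+2=\varphi^4+4=3\delta_1.\tag{4}$$

**Haagerup and extended Haagerup.** Here $t>3$. The summands of $\rho^2$ other than $\mathbf 1$ are $\rho$ and the vertices at distance $4$.

Among the four graphs, a leaf at distance $4$ occurs only in one of the Haagerup graphs. There it is the only even leaf besides the root, and it has dimension $(1+\sqrt{13})/2$. If it lay in $\mathcal E_0$, then $\mathcal E_0$ would have rank two, and this dimension would satisfy $x^2=1+kx$ with $k\in\mathbb Z$. That is impossible, since its norm is $-3$.

So $\mathbf 1$ is the only summand of $\rho^2$ in $\mathcal E_0$. For simple $\xi,\xi'\in\mathcal E_0$, we get
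$$\langle\xi\rho,\xi'\rho\rangle=\langle\bar\xi'\xi,\rho^2\rangle=\langle\xi,\xi'\rangle.$$
The objects $\xi\rho$ are therefore simple, distinct and outside $\mathcal E_0$. Hence $[\mathcal E:\mathcal E_0]\ge1+t^2>10$. ∎

## 5. Proof that $\mathcal Q\cap[1,10]\subset L$

Suppose not. By Corollary B there is a smallest $d\in\mathcal Q\setminus L$, and $d\le10$. Since $d$ is an algebraic integer and $d\notin\{1,\dots,10\}$, it is irrational. Let $d'$ be its smallest conjugate. Take $A,\mathcal C,\mathcal F,\mathcal D$ as in (F3), and use the notation of Lemma 4. Note that $r\ge2$.

The set $L$ contains every product of two of its elements that is at most $10$. Indeed, the only irrational such products with both factors greater than $1$ are $2\delta_1$ and $2\delta_2$. By minimality, $d$ is not a product of two elements of $\mathcal Q$ greater than $1$. This has three consequences.

1. By (F2), $\mathcal D$ is a maximal proper fusion subcategory of $\mathcal F$.
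2. By Lemma 4(c), $w_k\ge2$ for all $k\ge1$.
3. The number $d$ is not an integer multiple of $\delta_1$ or $\delta_2$. By Lemma 3(c), $d'<10/4.3<2.33$.

### The case $r\ge3$

Let $w=w_1$ be the smallest of $w_1,\dots,w_{r-1}$. Then $2\le w\le9/2$. All the $w_k$ are totally positive, and $d=1+\sum_{k\ge1}w_k$. So (3) in the list above shows that $w$ has a conjugate smaller than $1.33$.

The elements of $L\cap[2,9/2]$ are $2,3,\delta_1,4$, and all their conjugates exceed $1.38$. So $w\notin L$. In particular $w$ is irrational. Since $w<d$, minimality gives $w\notin\mathcal Q$.

By Lemma 4(b), $A_1$ does not lie in $\mathcal D$. By maximality of $\mathcal D$, the categories $\mathcal E=\langle A_1\rangle$ and $\mathcal D$ generate $\mathcal F$. Lemma 5 gives $d=[\mathcal E:\mathcal E\cap\mathcal D]$. By (F1) and Lemma 6, $d\in L$, a contradiction.

### The case $r=2$

Now $A=\mathbf 1\oplus X$ with $X$ simple and self-dual, of dimension $w=d-1\le9$. Also $\alpha(X)\cong A_1$. Put
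$$b=d_{\mathcal F}(A_1^0),\qquad u=w/b,\qquad s=\operatorname{Tr}(c_{X,X}^2).$$
By Lemma 4(b) and minimality, $b\in L$. By (F1), $u$ is dominant. By (F4), $w+s=bd$, so
$$\frac sw=b-1+\frac1u.\tag{5}$$
By the Verlinde formula, $s/w$ is an eigenvalue of the fusion matrix of $X$. It is therefore an algebraic integer whose conjugates all have modulus at most $w$. By (5), **$u$ is a unit**.

If $u=1$, then $s=w^2=\operatorname{Tr}(1_{X\otimes X})$. As $c_{X,X}^2$ is unitary, this forces $c_{X,X}^2=1$. Then $\langle X\rangle$ is symmetric, so $w$ is an integer by [DR], a contradiction.

Thus $u$ is irrational and $u\ge\varphi^2$. Hence $b\le9/\varphi^2<\delta_1$, and $b\in\{1,2,3\}$.

**Suppose $b=3$.** Then $u\le3$, so $u=\varphi^2$ and $d=(11+3\sqrt5)/2$. But then $(d-d')^2/(dd')=45/19$ is not an algebraic integer, contrary to Lemma 3(a).

**Suppose $b=2$.** Then $d=1+2u$ and $d'=1+2u'>1$, where $u'$ is a conjugate of $u$. Write
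$$y=\frac{(d-d')^2}{dd'}=4z,\qquad z=\frac{(u-u')^2}{dd'}.$$
Both $4z$ and $dd'z$ are algebraic integers, and $dd'\equiv1\pmod2$. So $z$ is an algebraic integer, and it is dominant by Lemma 3(a).

Since $d/d'<10$, we have $y<8.1$. So $z\in\{1,2\}$ and $y\in\{4,8\}$. By Lemma 3(b), $d$ is a rational multiple of $2+\sqrt2$ or of $3+\sqrt6$. These have norms $2$ and $3$, so $d$ is an integer multiple. The conditions $d'>1$ and $d\le10$ leave only $d=4+2\sqrt2\in L$, a contradiction.

**Suppose $b=1$.** Then $w=u$ is a dominant unit, and $s/w=1/w$ by (5). So every conjugate of $w$ lies in $[1/w,w]$. Consequently
$$x=\frac{d^2}{w}=w+w^{-1}+2$$
is a dominant d-number whose conjugates all lie in $[4,100/9]$.

If $x$ is rational, then $x=n+4$ for an integer $n$ with $1\le n\le7$. This gives $d=\delta_n\in L$.

If $x$ is irrational, then $x/x'\le25/9$, so the number $y$ of Lemma 3 is less than $2$. By Lemma 3(c), $x=k\delta_1$ for an integer $k$. The inequalities
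$$k\,\frac{5-\sqrt5}2\ge4,\qquad k\,\frac{5+\sqrt5}2\le\frac{100}9$$
force $k=3$. By (4), $d=\gamma\in L$.

Every case gives a contradiction, so $\mathcal Q\cap[1,10]\subset L$. ∎

## 6. Realization

We complete the proof of Theorem C using known examples.

**Integers.** Cyclic permutation orbifolds realize every positive integer [CKL].

**The values $\delta_1,\delta_2,\delta_4,2\delta_2,\beta,\gamma$.** By Lemma 6, each equals $[\mathcal E:\mathcal E_0]$, where $\mathcal E$ is the even part of a subfactor of index less than $4$. For every such $\mathcal E$, Bischoff [B1] constructed a completely rational net $\mathcal A$ with $\operatorname{Rep}\mathcal A\simeq Z(\mathcal E)$. By (F1) and (F2), this category contains a connected commutative Q-system of dimension $[\mathcal E:\mathcal E_0]$. By [LR], that Q-system defines a local extension of $\mathcal A$ with the same index.

**The value $2\delta_1$.** Take the tensor product of inclusions of indices $2$ and $\delta_1$.

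**The value $\delta_3$.** Consider the conformal embedding $(G_2)_3\subset(E_6)_1$, studied by Xu and in Ostrik's appendix to [CMS]. The vacuum module of $(E_6)_1$ restricts to the sum of the vacuum module and one simple module of quantum dimension $(5+\sqrt{21})/2$. For loop group nets, quantum and statistical dimensions agree [G]. The index is therefore $(7+\sqrt{21})/2$.

This proves $L\setminus\{\delta_5,\delta_6,\delta_7\}\subset\mathcal J$.

**The values $\delta_5,\delta_6,\delta_7$ lie in $\mathcal Q$.** For $n=5,6,7$ there are unitary near-group categories with group $\mathbb Z/n$ and fusion rule $\rho^2=\bigoplus_g g\oplus n\rho$ [I, EG]. Here $d(\rho)=(n+\sqrt{n^2+4n})/2$. The pointed subcategory has index
$$1+\frac{d(\rho)^2}{n}=2+d(\rho)=\delta_n.$$
By (F2), $\delta_n\in\mathcal Q$.

Together with §5 and the inclusion $\mathcal J\subset\mathcal Q$, this proves Theorem C. ∎
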